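\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
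\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Standard and non-standard prime ideals in Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $K$ be a $p$-adic field and $G$ a $p$-valuable group. We determine, in terms of the Lie algebra of $G$, exactly when all faithful prime ideals of the rational Iwasawa algebra $KG$ are centrally generated, and exactly when all its prime ideals are virtually standard. Both properties hold for every nilpotent group. Both fail for a solvable group of dimension four, which disproves the conjectured statement for solvable groups. In characteristic $p$ there is no obstruction: for every $p$-valuable group, solvable or not, we prove that all prime ideals of the mod-$p$ Iwasawa algebra are standard.
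\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $p$ is any prime and $K$ is a finite extension of $\Qp$. We write $\OO$ for its valuation ring, $\pi$ for a uniformiser, $e$ for the ramification index and $k=\OO/\pi\OO$.

\subsection{Background}

To a compact $p$-adic Lie group $G$ one attaches the Noetherian rings
\[
\OO G:=\varprojlim \OO[G/N],\qquad kG:=\OO G/\pi\OO G,\qquad KG:=\OO G\otimes_{\OO}K,
\]
where $N$ runs over the open normal subgroups. We identify the prime ideals of $kG$ with those of $\OO G$ that contain $p$, and the prime ideals of $KG$ with those that do not. We assume that $G$ is \emph{$p$-valuable}, i.e.\ complete and of finite rank for some $p$-valuation \cite{Lazard}. Uniform groups and their closed subgroups are examples.

The questions raised by Ardakov and Brown in \cite[\S 6]{survey} ask, in various forms, whether normal subgroups and central elements account for all prime ideals. Jones made this precise as follows \cite[Definition 1.1, Conjecture 1.2]{Jones}.

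\begin{definition}
A prime ideal $P$ of $\OO G$ is \emph{standard} if it contains $H-1$ for a closed normal subgroup $H$ such that $G/H$ is torsionfree and the image of $P$ in $\OO(G/H)$ is generated by central elements. It is \emph{virtually standard} if, for some open normal subgroup $U$, the ideal $P\cap\OO U$ is the intersection of finitely many standard primes of $\OO U$.
\end{definition}

\begin{conjecture}\label{conj}
If $G$ is solvable and uniform, then all prime ideals of $\OO G$ are virtually standard, and those containing $p$ are standard.
\end{conjecture}

For primes containing $p$, this was proved by Ardakov for nilpotent groups \cite[Theorem A]{nilpotent}, and by Jones for abelian-by-procyclic groups \cite{APB}. In characteristic zero, Jones \cite[Theorem A]{Jones}, building on \cite{primitive}, proved it for the \emph{primitive} ideals of $KG$ when $G$ is nilpotent and uniform and $p>2$. For general primes the nilpotent case has remained open. The strongest result we know of is due to Jones and Woods \cite{JW}. It covers groups of class two, and groups whose Lie algebra is the positive part of a split semisimple Lie algebra with no component of type $C$.

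In this paper we find exactly the groups for which Conjecture \ref{conj} is true.

\subsection{Formulation via control}

For an ideal $I$ of $\OO G$, put $I^\dagger:=\{g\in G:g-1\in I\}$, and call $I$ \emph{faithful} if $I^\dagger=1$. A closed subgroup $H$ \emph{controls} a right ideal $I$ if $I=(I\cap\OO H)\OO G$. On dividing by $P^\dagger$, the problem becomes that of deciding whether faithful primes are controlled by the centre $Z(G)$. This is the form it takes in \cite[Conjecture A]{JW}.

Let $\fg$ be the $\Qp$-Lie algebra of $G$, and write $\fc(X)$ for the centraliser in $\fg$ of $X$. One obstruction in characteristic zero is well known: a simple (non-abelian) ideal of $\fg$ gives rise to primes through its finite-dimensional representations. We will see that there is precisely one other.

\begin{definition}
A \emph{resonant pair} in $\fg$ consists of an element $b\in\fg$ and a minimal non-zero ideal $\fm$ of $\fg$ such that
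\[
[\fg,[\fg,b]]=0\qquad\text{and}\qquad \fc(b)=\fc(\fm)\neq\fg .
\]
\end{definition}

\subsection{Main Results}

\begin{theo}\label{A}
Let $G$ be a $p$-valuable group with Lie algebra $\fg$.
\begin{enumerate}
\item[(i)] Every faithful prime ideal of $KG$ is controlled by $Z(G)$ if and only if $\fg$ has no simple ideal and no resonant pair.
\item[(ii)] Every prime ideal of $KG$ is virtually standard if and only if $\fg$ is solvable and no quotient of $\fg$ has a resonant pair.
\end{enumerate}
These conditions hold if $G$ is nilpotent. More generally, they hold if $\fg$ is solvable and $\ad\fg$ is closed under Jordan decomposition, for instance if $\fg$ is the Lie algebra of a solvable linear algebraic group over $\Qp$.
\end{theo}

Thus the standardness assertions of \cite[Theorem A]{Jones} hold for all prime ideals, and the nilpotent case of the conjecture is settled. On the other hand, resonant pairs occur in solvable Lie algebras of dimension four, so Conjecture \ref{conj} is false as stated. It fails even for maximal ideals of $KG$: see Example \ref{example}. The other half of the conjecture is true, and does not need solvability.

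\begin{theo}\label{B}
Let $G$ be any $p$-valuable group. Every faithful prime ideal of $kG$ is controlled by $Z(G)$. Consequently, every prime ideal of $kG$ is standard and completely prime.
\end{theo}

This confirms the expectation expressed in \cite[\S 1.4]{nilpotent}, and answers \cite[Questions N(i) and O]{survey} positively. Theorem \ref{A} rests on the following result, which also places no restriction on $G$. For an ideal $\fa$ of $\fg$, let $G_\fa:=\{g\in G:\log g\in\fa\}$.

\begin{theo}\label{C}
Let $G$ be a $p$-valuable group, let $\fu$ be the largest nilpotent ideal of $\fg$, and let $P$ be a faithful prime ideal of $KG$. Then $\fg$ has an ideal $\fa\subseteq Z(\fu)$ and a semisimple ideal $\fs$ such that $G_{\fa\oplus\fs}$ controls $P$, and $P\cap KG_\fs$ has finite codimension in $KG_\fs$. If $\fg$ has no resonant pair, then $\fa$ can be taken central in $\fg$.
\end{theo}

So for solvable $G$, faithful primes are always controlled by the Zalesskii subgroup $Z(G_\fu)$ of \cite{survey}. We do not attempt to list the non-standard primes that arise from resonant pairs.

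\begin{coro}\label{D}
If $G$ is $p$-valuable and $\fg$ is simple, then every non-zero two-sided ideal of $kG$ or of $KG$ has finite codimension.
\end{coro}

For $KG$ this was known for certain split groups of types $A$ and $D$, by work of Mann \cite{Mann1,Mann2} following the approach of Ardakov and Wadsley \cite{munster}.

\medskip

In section 3 we prove a general statement, Proposition \ref{key}, about elements of a filtered ring whose conjugates commute. We apply it in a ring of sequences, where the elements $(g^{p^n})_n$ all commute, and obtain Theorem \ref{B}. In section 4 we combine it with analytic continuation of unipotent automorphisms to treat nilpotent groups. Theorem \ref{C} is proved in section 5, and Theorem \ref{A} in section 6.

Several ideas come from earlier work. Measuring the growth of $p^n$-th powers of automorphisms, and reducing to primes that remain prime on their controller subgroup, are due to Ardakov \cite{nilpotent}; growth rates were developed further in \cite{APB}. Approximating an indicator function by $p$-power iteration is taken from \cite[\S 3.4]{Jones}, and is in the spirit of Kaplansky's non-archimedean Weierstrass theorem. Where those papers use a non-commutative valuation, we use Artin--Rees estimates.

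\section{Preliminaries}

\noindent\textbf{Notation:} We write ${}^gx=gxg^{-1}$ and $(g,h)=ghg^{-1}h^{-1}$. The letter $G$ always denotes a $p$-valuable group, and $\fg$ its Lie algebra.

\subsection{$p$-valuable groups}

We use the following facts from \cite{Lazard,DDMS}. The map $\log:G\to\fg$ is injective, $G$ is torsionfree, and $\Ad(g)$ is given by the convergent series $\exp(\ad\log g)$. Two elements commute exactly when their logarithms do. A closed subgroup $H$ is $p$-valuable, with $\Lie H=\Qp\log H$. For an ideal $\fa$, the set $G_\fa$ is a closed normal subgroup with Lie algebra $\fa$, and $G/G_\fa$ is $p$-valuable. In particular $Z(G)=G_{Z(\fg)}$. Since $\Ad(G)$ preserves every ideal of $\fg$, we have:

\begin{lemma}\label{conjugates}
If a closed subgroup $N$ is normalised by an open subgroup of $G$, then every finite intersection of $G$-conjugates of $N$ has Lie algebra $\Lie N$.\qed
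\end{lemma}

Fix an open, normal, uniform subgroup $G_0=\exp\LL$ of $G$, and put $G_n:=G_0^{p^n}=\exp(p^n\LL)$. By the Campbell--Hausdorff formula,
\begin{equation}\label{BCH}
(G_m,G_n)\subseteq G_{m+n},\qquad \exp(x)\exp(y)\equiv\exp(x+y) \bmod G_{2n}\quad (x,y\in p^n\LL).
\end{equation}

\subsection{Prime ideals and control}

The ring $\OO G$ is compact and local, and its one-sided ideals are closed. For a closed subgroup $H$, it is a direct product of copies of $\OO H$, as a left and as a right $\OO H$-module. It is therefore faithfully flat over $\OO H$. So $J\OO G\cap\OO H=J$ for right ideals $J$ of $\OO H$, and $J\mapsto J\OO G$ preserves finite intersections.

We regard elements $\mu\in\OO G$ as measures on $G$, and write $\mu_U\in\OO U$ for the restriction to an open subgroup $U$. Then $U$ controls a right ideal $J$ if and only if $\mu_U\in J$ for all $\mu\in J$. Let $J^\chi$ be the intersection of the open subgroups that control $J$. By \cite[Theorem A]{controller}, a closed subgroup controls $J$ if and only if it contains $J^\chi$.

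\begin{lemma}\label{basic}
Let $H,E$ be closed subgroups of $G$, and $N$ a closed normal subgroup.
\begin{enumerate}
\item[(i)] If $H$ controls a right ideal $J$ of $\OO G$, then $H\cap E$ controls $J\cap\OO E$.
\item[(ii)] If $P$ is a prime of $\OO G$, then the minimal primes above $P\cap\OO N$ form a finite $G$-orbit, with intersection $P\cap\OO N$.
\item[(iii)] If $I$ is a $G$-invariant prime of $\OO N$, then $I=P\cap\OO N$ for a prime $P$ of $\OO G$. If $I$ is faithful and $\Lie N$ contains every minimal ideal of $\fg$, then $P$ is faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each open subgroup $U\supseteq H$ controls $J$, so $U\cap E$ controls $J\cap\OO E$. These subgroups intersect in $H\cap E$.

(ii) A $G$-invariant ideal of $\OO N$ generates a right ideal of $\OO G$ which is two-sided. Hence $P\cap\OO N$ is $G$-prime, and \cite[Lemma 14.2]{Passman} applies.

(iii) Choose an ideal $P\supseteq I\OO G$ maximal subject to $P\cap\OO N=I$. It is prime because $I$ is. If $I$ is faithful then $P^\dagger\cap N=1$, so under the stated hypothesis $\Lie P^\dagger$ contains no minimal ideal and is zero.
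\end{proof}

The next definition and proposition are a version of the reduction to non-splitting primes in \cite[\S 5]{nilpotent} and \cite[\S 3.5]{Jones}.

\begin{definition}
A triple $(G,H,I)$ is \emph{tight} if $H$ is a closed normal subgroup of $G$, and $I$ is a faithful, $G$-invariant prime of $\OO H$ which no proper open subgroup of $H$ controls.
\end{definition}

\begin{proposition}\label{reduction}
Let $P$ be a faithful prime of $\OO G$. There is a tight triple $(G',H,I)$, with $G'$ open in $G$, such that for some $g_1,\dots,g_r\in G$
\begin{equation}\label{core}
P=({}^{g_1}I)\OO G\cap\dots\cap({}^{g_r}I)\OO G .
\end{equation}
In particular, $\fh=\Lie H$ is an ideal of $\fg$, the subgroup $G_\fh$ controls $P$, and $p\in I$ if and only if $p\in P$.
\end{proposition}

\begin{proof}
Consider all triples $(G',H,I)$ in which $G'$ is open, $H$ is closed and normal in $G'$, and $I$ is a $G'$-invariant prime of $\OO H$ satisfying (\ref{core}) for some elements $g_i$. One of them is $(G,G,P)$. Choose one for which the right $\OO G$-module $\OO G/I\OO G$ has least uniform dimension.

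Put $H'=I^\chi$, which is normal in $G'$, and $J=I\cap\OO H'$. By Lemma \ref{basic}(ii), $J=I_1\cap\dots\cap I_m$, where the $I_j$ are the distinct minimal primes above $J$, and they are conjugate under $H$. The stabiliser $G''$ of $I_1$ in $G'$ is open, and $I\OO G=\bigcap_j I_j\OO G$. So $(G'',H',I_1)$ is among our triples.

The ideals $(\bigcap_{i\neq j}I_i)/J$ of $\OO H'/J$ are independent. The $j$-th of them embeds as a non-zero ideal in $\OO H'/I_j$, so by Goldie's theorem it contains a copy of the right module $\OO H'/I_j$. By flatness, $\OO G/I\OO G$ contains the direct sum of the $m$ isomorphic modules $\OO G/I_j\OO G$. Minimality forces $m=1$.

So $J$ is prime, and no proper open subgroup of $H'$ controls it, as $H'=I^\chi$. By (\ref{core}), finitely many conjugates of $J^\dagger$ intersect inside $P^\dagger=1$, so $J^\dagger=1$ by Lemma \ref{conjugates}. Thus $(G',H',J)$ is as required.
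\end{proof}

\subsection{Filtrations}

A \emph{filtration} on a ring $B$ is a map $v:B\to\mathbb{R}\cup\{\infty\}$ with $v(0)=\infty$, $v(1)=0$, $v(a-a')\geq\min\{v(a),v(a')\}$ and $v(aa')\geq v(a)+v(a')$. The \emph{growth rate} of $a$ is
\[
\rho(a):=\lim_{n\to\infty}v(a^n)/n\in[v(a),\infty].
\]
We have $\rho(a^n)=n\rho(a)$, and $\rho$ restricts to a filtration on any commutative subring. These are the usual properties of the ultrametric spectral radius.

Let $g_1,\dots,g_d$ be an ordered basis of $G_0$, and put $\mathbf{b}^\alpha=(g_1-1)^{\alpha_1}\cdots(g_d-1)^{\alpha_d}$. Each element of $\OO G$ is uniquely a series $\sum\lambda_{\alpha,g}\mathbf{b}^\alpha g$ with $\lambda_{\alpha,g}\in\OO$, where $\alpha\in\mathbb{N}^d$ and $g$ runs over a transversal to $G_0$. For an integer $T\geq2$, define
\[
w_T\Big(\sum\lambda_{\alpha,g}\mathbf{b}^\alpha g\Big):=\min\{T\,v_\pi(\lambda_{\alpha,g})+|\alpha|\}.
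\]
On $\OO G_0$ this is the additive form of one of the norms of Schneider and Teitelbaum. By \cite[Proposition 4.2, Theorem 4.5]{ST} it is a filtration, and its graded ring is the polynomial ring $k[X_0,\dots,X_d]$ on the symbols of $\pi,g_1-1,\dots,g_d-1$. Since $w_T(g-1)\geq1$ for all $g\in G_0$, it is invariant under automorphisms of $G_0$. So $w_T$ is a filtration on $\OO G$, and it defines the compact topology.

We write $v_T$ for the quotient filtration on any quotient of $\OO G$ by a left ideal. It is separated, and on quotients of $kG$ it does not depend on $T$.

For $g\in G_0$, the binomial theorem gives $w_T(g^{p^s}-1)\geq\min_{0\leq j\leq s}\{(s-j)T+p^j\}$. Since $p^i\geq i+1$, it follows that
\begin{equation}\label{estimate}
w_{p^n}(g-1)\geq(m+1)p^n\qquad\text{for all }g\in G_{n+m},\ n\geq1,\ m\geq0 .
\end{equation}

The next lemma is the usual division by a standard basis. The point is its uniformity in $T$.

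\begin{lemma}\label{division}
Let $M$ be a left ideal of $\OO G$.
\begin{enumerate}
\item[(i)] For each $T$ there are $f_1,\dots,f_r\in M$ and $\kappa\geq0$ such that every $f\in M$ can be written as $\sum a_if_i$ with $w_T(a_i)\geq w_T(f)-\kappa$.
\item[(ii)] If $\OO G/M$ is $\pi$-torsionfree, then the same $f_i$ and $\kappa$ serve for all large $T$. Moreover, for all large $T$, we have $v_T(\pi a)=T+v_T(a)$ for every $a\in\OO G/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose the $f_i$ so that their symbols generate $\gr M$ over the Noetherian ring $\gr\OO G_0$, and use successive approximation.

(ii) Let $\overline M$ be the image of $M$ in $kG$. Choose $f_i\in M$ whose reductions $\overline{f_i}$ are non-zero and have symbols generating $\gr\overline M$ over $k[X_1,\dots,X_d]$. Let $\kappa$ bound the degrees of these symbols. Choose a set of monomials $\mathbf{b}^\alpha g$ whose symbols give a $k$-basis of $\gr kG/\gr\overline M$, and let $W$ be their closed $\OO$-span. Then $W\cap M=0$. Indeed, a non-zero element of $W\cap M$, divided by the largest possible power of $\pi$, stays in $W\cap M$, and the symbol of its reduction contradicts the choice of monomials.

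Let $T>\kappa$. In $\gr_{w_T}\OO G=(\gr kG)[X_0]$ the symbol of $f_i$ equals that of $\overline{f_i}$. So $\gr_{w_T}\OO G$ is the sum of $\gr W$ and the submodule generated by these symbols. By successive approximation, every $f\in\OO G$ can be written as
\[
f=\sum a_if_i+f',\qquad f'\in W,\quad w_T(f')\geq w_T(f),\quad w_T(a_i)\geq w_T(f)-\kappa .
\]
If $f\in M$ then $f'=0$. In general $f'$ depends only on $f+M$, so $(W,w_T)\to(\OO G/M,v_T)$ is an $\OO$-linear bijection preserving the filtrations. Both claims follow.
\end{proof}

\begin{lemma}\label{AR}
Let $R$ be a non-zero quotient ring of $\OO G$, and let $q\in R$.
\begin{enumerate}
\item[(i)] Suppose $a\mapsto aq$ is injective on a left ideal $M$ of $R$. For each $T$ there is $\kappa$ such that $v_T(aq)\leq v_T(a)+\kappa$ for all $a\in M$.
\item[(ii)] If $q$ has infinite growth rate for some $v_T$, then $q$ is nilpotent.
\item[(iii)] Suppose $a\mapsto aq$ is injective on $R$, and $R$ is either $\pi$-torsionfree or killed by $\pi$. There is $\kappa$ such that, for all large $T$, we have $v_T(aq)\leq v_T(a)+\kappa T$ for every $a\in R$.
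\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{division}(i) to the preimage of $Mq$, and let $f_i$ have image $r_iq$, with $r_i\in M$. Given $a\in M$, lift $aq$ to $f$ with $w_T(f)=v_T(aq)$, and write $f=\sum a_if_i$. Cancelling $q$ gives $a=\sum a_ir_i$, so $v_T(a)\geq v_T(aq)-\kappa$.

(ii) The left annihilators of the powers of $q$ stabilise, so (i) applies to $M=Rq^n$ for some $n$. Then $v_T(q^{n+j})\leq v_T(q^n)+j\kappa$ for all $j$. Infinite growth rate forces $q^n=0$.

(iii) If $\pi R=0$, this is (i). Otherwise apply Lemma \ref{division}(ii) to the preimage of $\{r\in R:\pi^jr\in Rq\text{ for some }j\}$. Choose $j$ so that each $\pi^jf_i$ has image of the form $r_iq$. As in (i), we obtain $\pi^ja=\sum a_ir_i$, so $v_T(\pi^ja)\geq v_T(aq)-\kappa$ with $\kappa$ independent of $T$. By Lemma \ref{division}(ii) applied to $R$, the left hand side is $jT+v_T(a)$ for large $T$.
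\end{proof}

\section{Commuting Conjugates}

In this section and the next two, $(G,H,I)$ is a tight triple, except in the proofs of the main results. We put
\[
\fh:=\Lie H,\qquad R_H:=\OO H/I,\qquad R:=\OO G/I\OO G,
\]
and let $\tau:\OO G\to R$ be the natural map. As a right $R_H$-module, $R$ is a product of copies of $R_H$. So $R$ is $\pi$-torsionfree or killed by $\pi$, and right multiplication by a regular element of $R_H$ is injective on $R$.

\begin{lemma}\label{unipotent}
Let $\fa$ be an abelian ideal of $\fg$, and let $a\in H\cap G_\fa$. If $\tau(a)-1$ has infinite growth rate for some $v_T$, then $a=1$.
\end{lemma}

\begin{proof}
The element $\tau(a)-1$ is nilpotent by Lemma \ref{AR}(ii). It lies in the image of $\OO(H\cap G_\fa)$, which is commutative, and semiprime by Lemma \ref{basic}(ii). So $\tau(a)=1$, and $I$ is faithful.
\end{proof}

\subsection{An approximation argument}

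\begin{proposition}\label{key}
Let $B$ be a ring with a filtration $v\geq0$ such that $v(p)>0$, and let $\sigma:\OO H\to B$ be a ring homomorphism with $\sigma(I)=0$. Let $H$ act on $B$ by conjugation via $\sigma$, and let $c\in B$. Suppose that:
\begin{enumerate}
\item[(a)] for each $q\in\OO H$ regular modulo $I$, there is $\kappa\geq0$ such that $v(a\sigma(q))\leq v(a)+\kappa$ for all $a\in B$;
\item[(b)] the conjugates ${}^hc$, for $h\in H$, commute with each other;
\item[(c)] for each $M\in\mathbb{R}$ there is an open subgroup $V$ of $H$ such that $v(\sigma(\nu)c-c\sigma(\nu))\geq M$ for all $\nu\in\OO V$.
\end{enumerate}
Then $\rho({}^hc-c)=\infty$ for every $h\in H$.
\end{proposition}

\begin{proof}
Since $v\geq0$, multiplication by units preserves $v$. Let $C$ be the commutative subring generated by the ${}^hc$. The elements with property (c) form an $H$-stable subring of $B$, so every element of $C$ has this property.

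\medskip\noindent\emph{Step 1: a ring of functions.} Let $\mathcal{F}$ be the set of functions $H\to C$ of the form
\[
F(h)=\sum_i a_i\cdot{}^ha_i'\qquad(a_i,a_i'\in C,\text{ finite sum}).
\]
It is a ring containing the constants, and it is stable under right translation. By (c), its members are continuous for $v$, and hence for $\rho$.

Let $F\in\mathcal{F}$, $\mu\in I$ and $M\in\mathbb{R}$. For an open subgroup $V$ with left coset representatives $h_j$, write $\mu=\sum_jh_j\nu_j$ with $\nu_j\in\OO V$. In the identity $\sum_ia_i\sigma(\mu)a_i'=0$, move each $a_i'$ to the left of each $\sigma(\nu_j)$. By (c), for all sufficiently small $V$ we obtain
\begin{equation}\label{riemann}
v\Big(\sum_jF(h_j)\sigma(h_j\nu_j)\Big)\geq M .
\end{equation}

\medskip\noindent\emph{Step 2: approximating an indicator function.} Let $f(h)={}^hc-c$, so $f\in\mathcal{F}$. Suppose for a contradiction that $\lambda:=\inf_h\rho(f(h))$ is finite. Form the graded ring
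\[
\gr C=\bigoplus_{\beta\geq0}C_{\geq\beta}/C_{>\beta}
\]
with respect to $\rho$. It is an $\Fp$-algebra, and non-zero homogeneous elements have non-zero powers. By continuity and compactness $\lambda$ is attained. So the class $\overline f(h)$ of $f(h)$ in degree $\lambda$ is a locally constant function of $h$, which vanishes at $1$ but not everywhere.

Let $S$ be a set of values of $\overline f$, maximal subject to its product being non-zero. Then $S\neq\emptyset$ and $0\notin S$, so $X=\{h:\overline f(h)\notin S\}$ is a non-empty, proper, open and closed subset of $H$. Lift the elements of $S$ to $y_1,\dots,y_s\in C$, and put
\[
y=y_1\cdots y_s,\qquad z_0=y^2,\qquad F_0(h)=y\prod_{i=1}^s(y_i-f(h)).
\]
Then $\beta:=\rho(z_0)=2s\lambda$ is finite. If $h\in X$, the symbol of $y$ annihilates $\overline f(h)$, by maximality of $S$. If $h\notin X$, one of the factors $y_i-f(h)$ lies in $C_{>\lambda}$. Hence
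\[
F_0(h)\equiv 1_X(h)z_0\pmod{C_{>\beta}}\qquad\text{for all }h\in H.
\]

Consider the $\Fp$-span of the constant functions and the right translates of $1_X$. The group $H$ acts on it through a finite $p$-group, so there is a non-zero fixed vector modulo the constants. Represent it by a function $\theta$ with $\theta(1)=0$. Then $\theta:H\to\Fp$ is a non-zero continuous homomorphism. Let $U$ be its kernel. A suitable $\mathbb{Z}$-linear combination $F_1\in\mathcal{F}$ of $z_0$ and the translates of $F_0$ satisfies $F_1(h)\equiv\theta(h)z_0\pmod{C_{>\beta}}$.

Say that a pair $(F,z)\in\mathcal{F}\times C$ has \emph{precision $\varepsilon$} if $\rho(z)<\infty$ and
\[
\rho\big(F(h)-1_U(h)z\big)\geq\rho(z)+\varepsilon\qquad\text{for all }h\in H.
\]
By compactness, $(z_0^{p-1}-F_1^{p-1},z_0^{p-1})$ has some positive precision. If $(F,z)$ has precision $\varepsilon>0$, then $(F^p,z^p)$ has precision $\varepsilon+\min\{\varepsilon,v(p)\}$ by the binomial theorem. So there are pairs of arbitrarily large precision.

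\medskip\noindent\emph{Step 3: the contradiction.} The set $\{\mu_U:\mu\in I\}$ is an $H$-invariant ideal of $\OO U$, so the right ideal of $\OO H$ it generates is two-sided. As $U$ does not control $I$, this ideal is not contained in the prime $I$. It therefore contains an element regular modulo $I$, say
\[
q=\sum_l(\mu_l)_U\,h_l'\qquad(\mu_l\in I,\ h_l'\in H).
\]
Take $\kappa$ as in (a), take a pair $(F,z)$ of precision $\kappa+2$, and put $M=\rho(z)+\kappa+1$.

If $V\subseteq U$, then $\mu_U=\sum_j1_U(h_j)h_j\nu_j$ in the notation of Step 1. So for $\mu\in I$ and $V$ small, (\ref{riemann}) shows that $z\sigma(\mu_U)$ differs from
\[
\sum_j\big(1_U(h_j)z-F(h_j)\big)\sigma(h_j\nu_j)
\]
by an element of value at least $M$. Applying this to each $\mu_l$ gives
\[
z\sigma(q)=r_0+\sum_{j=1}^ma_jr_j,\qquad r_j\in B,\quad v(r_0)\geq M,\quad a_j\in C,\quad\rho(a_j)>M .
\]
Multiply on the left by $u\in C$ and use (a). This gives
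\[
v(uz)\geq\min\{v(u)+M,\ v(ua_1),\dots,v(ua_m)\}-\kappa .
\]
Since $C$ is commutative, induction on $n$ yields
\[
v(uz^n)\geq\min_{|\alpha|\leq n}\big\{v(ua_1^{\alpha_1}\cdots a_m^{\alpha_m})+(n-|\alpha|)M\big\}-n\kappa\qquad(u\in C).
\]
As $\rho(a_j)>M$, the numbers $v(a_j^i)-iM$, for $i\geq0$, are bounded below. Taking $u=1$, we see that $v(z^n)-n(M-\kappa)$ is bounded below. So $\rho(z)\geq M-\kappa=\rho(z)+1$, which is absurd.
\end{proof}

Our first application is a variant of \cite[Theorem 3.16]{Jones}, the result on which \cite{JW} is based.

\begin{corollary}\label{class2}
Let $\fa\subseteq\fh$ be an abelian ideal of $\fg$, and let $x\in\fg$ satisfy $[x,\fh]\subseteq\fa$ and $[x,\fa]=0$. Then $[x,\fh]=0$.
\end{corollary}

\begin{proof}
We may assume $x\in\LL$. Take $B=R$, $v=v_p$ in the sense of section 2.3 (that is, $T=p$), $\sigma=\tau$ and $c=\tau(\exp x)$. Condition (a) follows from Lemma \ref{AR}(i), and (c) from (\ref{estimate}). For $h\in H$, the element $y=\Ad(h)x-x$ lies in $\fa$. So (b) holds, and ${}^hc-c=(\tau(\exp y)-1)c$.

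By Proposition \ref{key}, $\tau(\exp y)-1$ has infinite growth rate. Since $\exp y=(h,\exp x)\in H\cap G_\fa$, Lemma \ref{unipotent} gives $y=0$.
\end{proof}

\subsection{A ring of sequences}

Define
\[
N:=\{g\in G:\tau(g)-1\in\pi R\},\qquad\fn:=\Lie N .
\]
Then $N$ is closed and normal in $G$. It lies in $H$, because $R/\pi R$ surjects onto $k(G/H)$. Note also that $\pi R\cap R_H=\pi R_H$.

\begin{theorem}\label{modp}
For every tight triple, $[\fg,\fh]\subseteq\fn$.
\end{theorem}

\begin{proof}
On the ring of sequences $\mathbf{a}=(a_n)_{n\geq1}$ in $R$, define a filtration by
\[
v(\mathbf{a}):=\liminf_{n\to\infty}\ p^{-n}v_{T_n}(a_n),\qquad T_n:=p^n.
\]
Let $B$ be the quotient of this ring by the ideal $v^{-1}(\infty)$, and let $\sigma$ be the diagonal map. Then $v\geq0$ and $v(p)\geq1$. Condition (a) of Proposition \ref{key} holds by Lemma \ref{AR}(iii).

For $x\in\LL$, put $\mathbf{e}(x):=(\tau(\exp p^nx))_n\in B$. By (\ref{estimate}), two sequences of group elements whose $n$-th terms agree modulo $G_{2n}$ have the same image in $B$. So by (\ref{BCH}),
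\[
\mathbf{e}(x)\mathbf{e}(x')=\mathbf{e}(x+x'),\qquad {}^h\mathbf{e}(x)=\mathbf{e}(\Ad(h)x).
\]
In particular $c=\mathbf{e}(x)$ satisfies (b).

If $g\in G_n$ and $u\in H\cap G_m$, then $ug-gu=((u,g)-1)gu$, so $w_{T_n}(ug-gu)\geq(m+1)p^n$ by (\ref{BCH}) and (\ref{estimate}). By linearity and continuity, the same bound holds with $u$ replaced by any $\nu\in\OO(H\cap G_m)$. Hence $v(\sigma(\nu)c-c\sigma(\nu))\geq m+1$, which gives (c).

Now fix $h\in H$ and put $y=\Ad(h)x-x$. By Proposition \ref{key}, the element $\mathbf{e}(y)-1=({}^hc-c)c^{-1}$ has infinite growth rate. Let $a$ be the image of $\exp(y)-1$ in $R/\pi R$, a ring whose filtration is independent of $T$. The $n$-th term of $(\mathbf{e}(y)-1)^j$ reduces to $a^{jp^n}$, and reduction does not decrease $v_T$. Therefore
\[
v\big((\mathbf{e}(y)-1)^j\big)\leq j\rho(a)\qquad\text{for all }j\geq1,
\]
and so $\rho(a)=\infty$. By Lemma \ref{AR}(ii), $a^{p^n}=0$ for some $n$, that is, $\exp(p^ny)\in N$. Thus $\Ad(H)$ acts trivially on $\fg/\fn$, and the theorem follows.
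\end{proof}

\subsection{Control Theorem in characteristic $p$}

\begin{proof}[Proof of Theorem \ref{B}]
Let $P$ be a faithful prime of $\OO G$ containing $p$, and take the tight triple of Proposition \ref{reduction}. Then $\pi\in I$, so $N=I^\dagger=1$. By Theorem \ref{modp}, $\fh$ is central in $\fg$. Hence $Z(G)\supseteq G_\fh$ controls $P$.

For an arbitrary prime $P$ of $kG$, the group $G/P^\dagger$ is torsionfree \cite[\S 1.3]{nilpotent}, and hence $p$-valuable. The image of $P$ in $k(G/P^\dagger)$ is faithful, so it is generated by a faithful prime of $kZ(G/P^\dagger)$. Thus $P$ is standard. Every ideal of this form is completely prime by \cite[Theorem A]{nilpotent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Here $Z(G)=1$. By Theorem \ref{B}, a non-zero prime $P$ of $kG$ has $P^\dagger\neq1$, so $P^\dagger$ is open and $P$ has finite codimension. Any non-zero ideal of the Noetherian ring $kG$ contains a product of non-zero primes, so it too has finite codimension.

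If $J$ is a non-zero ideal of $KG$, then $J\cap\OO G$ has non-zero image in $kG$. So the compact $\OO$-module $\OO G/(J\cap\OO G)$ is finite modulo $\pi$, and hence finitely generated.
\end{proof}

\section{Unipotent Automorphisms}

In this section and the next, we assume that $p\notin I$. We write $\fu$ for the largest nilpotent ideal of $\fg$.

\subsection{The Logarithm}

By Lemma \ref{division}(ii), we can fix $T$ so that $v:=v_T/eT$ satisfies $v(pa)=1+v(a)$ on $R$. Then $v$ extends to $R[1/p]$, whose completion $\widehat R$ is a Banach $\Qp$-algebra. From now on, $\rho$ is the growth rate for $v$. If $v(a)\geq2$, then $a$ and $\log(1+a)$ are multiples of each other by commuting elements of non-negative value, so they have the same growth rate.

Choose $\LL'=p^j\LL$ so that $v(\tau(\exp x)-1)\geq2$ for all $x\in\LL'$, and put
\[
\ell(x):=\log\tau(\exp x)\in\widehat R\qquad(x\in\LL').
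\]
Then $v(\ell(x))\geq2$ and $\tau(\exp x)=\exp\ell(x)$. The formula $\exp(x+y)=\lim(\exp(p^nx)\exp(p^ny))^{p^{-n}}$ shows that $\ell$ is additive, so it extends to a $\Qp$-linear map $\ell:\fg\to\widehat R$. This map is $G$-equivariant, and hence a Lie homomorphism. It is injective on $\fh$, since $I$ is faithful.

If $y\in\fn$, then taking repeated $p$-th powers shows that, for some integer $r_0$,
\begin{equation}\label{bounded}
\tau(\exp p^ry)-1\in p^{r-r_0}R_H\qquad\text{for all large }r.
\end{equation}
We will also use the following remark. If $M'\subseteq M$ are finitely generated modules over a Noetherian ring, then the $p$-power torsion of $M/M'$ is killed by some $p^{j_0}$, and so
\begin{equation}\label{padicAR}
p^jM\cap M'\subseteq p^{j-j_0}M'\qquad\text{for all }j\geq j_0 .
\end{equation}

\subsection{Analytic continuation}

The idea of the next proof is that the kernel of $\tau$, restricted to a small enough subgroup, is respected by $\exp(s\ad x)$ even when $s\in\Qp$ is large.

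\begin{proposition}\label{continuation}
The ideal $\fu\cap\fn$ is central in $\fu$.
\end{proposition}

\begin{proof}
Suppose not. Since $\fu$ is nilpotent, there are $y\in\fu\cap\fn$ and $x\in\fu\cap\LL$ such that $z=[x,y]$ is a non-zero element of $Z(\fu)$. Take $r_0$ as in (\ref{bounded}) for this $y$.

Fix $m\geq0$, and let $\delta=p^{-m}\ad x$, a nilpotent derivation of $\fg$. Choose $n$ such that $\frac{1}{i!}\delta^i(p^n\LL)\subseteq\LL'$ for all $i\geq0$. For $s\in\Zp$, the automorphism $\exp(s\delta)$ of $\fg$ maps $p^n\LL$ into $\LL'$. It therefore induces a continuous homomorphism $G_n\to G$, and a ring homomorphism $\varphi_s:\OO G_n\to\OO G$. For $u\in p^n\LL$,
\[
\tau\varphi_s(\exp u)=\exp\Big(\sum_is^i\,\ell(\delta^iu/i!)\Big).
\]
The right hand side defines an element of the Banach algebra $\widehat R\langle s\rangle$ of restricted power series in a central variable $s$, and it depends continuously on $u$. Integrating against $\mu\in\OO G_n$, we see that the function $s\mapsto\tau\varphi_s(\mu)$ on $\Zp$ is given by an element of $\widehat R\langle s\rangle$.

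For $s\in p^m\Zp$, the map $\varphi_s$ is conjugation by $\exp(sp^{-m}x)\in G$. So if $\tau(\mu)=0$, this power series vanishes on $p^m\Zp$, and is therefore zero. Taking $s=1$, we conclude that $\varphi_1$ induces a ring homomorphism
\[
\psi:R_n\to R,\qquad R_n:=\tau(\OO G_n).
\]

Take $r$ large, and put $a=\tau(\exp p^ry)-1\in R_n$. The $R_n$-module $R$ is finitely generated. So by (\ref{bounded}) and (\ref{padicAR}), there is $j_0$ such that $a^i\in p^{i(r-r_0)-j_0}R_n$ for all large $i$. Applying $\psi$ gives $\rho(\psi(a))\geq r-r_0$. But $\exp(\delta)y=y+p^{-m}z$, so
\[
\log(1+\psi(a))=p^r\big(\ell(y)+p^{-m}\ell(z)\big).
\]
Hence $\rho(\ell(y)+p^{-m}\ell(z))\geq-r_0$. Since $\ell(y)$ and $\ell(z)$ commute,
\[
\rho(\ell(z))\geq m+\min\{-r_0,\rho(\ell(y))\}.
\]
Here $m$ is arbitrary and $r_0$ does not depend on it, so $\rho(\ell(z))=\infty$. Thus $\tau(\exp p^rz)-1$ has infinite growth rate for large $r$. As $z\in Z(\fu)\cap\fh$, Lemma \ref{unipotent} gives $z=0$, a contradiction.
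\end{proof}

\subsection{Control Theorem for nilpotent groups}

\begin{theorem}\label{nilradical}
We have $[\fu,\fh]=0$.
\end{theorem}

\begin{proof}
Let $x\in\fu$. By Theorem \ref{modp}, $[x,\fh]\subseteq\fu\cap\fn$. By Proposition \ref{continuation}, $\fu\cap\fn$ is an abelian ideal commuting with $x$. Now apply Corollary \ref{class2}.
\end{proof}

\begin{corollary}\label{nilpotent}
For every nilpotent $p$-valuable group $G$, all faithful prime ideals of $KG$ are controlled by $Z(G)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{nilradical}, with $\fu=\fg$, to the triple given by Proposition \ref{reduction}.
\end{proof}

\section{Resonant Pairs}

\subsection{The structure of $\fh$}

Let $\fa$ be the solvable radical of $\fh$. It is a solvable ideal of $\fg$, so $[\fa,\fa]\subseteq\fu$. By Theorem \ref{nilradical} it follows that $\fa$ is nilpotent, so $\fa\subseteq\fu$. By the same theorem, $\fa$ is then central in both $\fu$ and $\fh$. Therefore
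\[
\fh=\fa\oplus\fs,\qquad \fa\subseteq Z(\fu),
\]
where $\fs=[\fh,\fh]$ is a semisimple ideal of $\fg$. By Theorem \ref{modp}, $\fs\subseteq\fn$.

The group $A:=H\cap G_\fa$ is central in $H$. So $D:=\tau(\OO A)$ is a complete local domain, and the prime ring $R_H$ is torsionfree over it.

\begin{lemma}\label{finite}
Let $A'$ be a closed subgroup of $A$ with $\Lie A'+[\fg,\fa]=\fa$. Then $R_H$, and hence $D$, is a finitely generated $\tau(\OO A')$-module.
\end{lemma}

\begin{proof}
By Theorem \ref{modp}, $\Lie A'+\fn=\fh$, so $A'N$ is open in $H$. Thus $R_H/\pi R_H$, which is a quotient of $k(H/N)$, is finitely generated over $kA'$. The claim follows from the topological Nakayama lemma.
\end{proof}

\begin{lemma}\label{semisimple}
There is an open subgroup $S$ of $H\cap G_\fs$ such that $\tau(\OO S)[1/p]$ is finite-dimensional over $K$.
\end{lemma}

\begin{proof}
By (\ref{bounded}), $\ell(\fs)\subseteq R_H[1/p]$. This ring embeds in $R_H\otimes_DF$, where $F=\Frac D$, and the latter is finite-dimensional over $F$ by Lemma \ref{finite}. By highest weight theory, every finite-dimensional representation of $\fs$ over an algebraic closure of $F$ is defined over a finite extension of $\Qp$. Applying this to left multiplication, we find that the $K$-algebra generated by $\ell(\fs)$ is finite-dimensional. It is therefore closed in $\widehat R$, and it contains $\tau(\OO S)$ for $S=H\cap\exp(\fs\cap\LL')$.
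\end{proof}

\subsection{Eigenvectors}

\begin{theorem}\label{resonance}
If $[\fg,\fa]\neq0$, then $\fg$ has a resonant pair.
\end{theorem}

\begin{proof}
\emph{Step 1: $\fg$ acts on $\fa$ by commuting operators.} Let $\fl$ be a Levi subalgebra of $\fg$. Then $\fa=\fa^\fl\oplus[\fl,\fa]$, so Lemma \ref{finite} applies to $A'=\{a\in A:\log a\in\fa^\fl\}$. For $x\in\fl\cap\LL$, conjugation by $\exp x$ fixes $\tau(\OO A')$ pointwise, so it has finite order on the field $\Frac D$. Since $A$ embeds in $D$, this forces $[x,\fa]=0$. Thus $\fa$ is centralised by $\fl+\fu$, which contains $[\fg,\fg]$.

We therefore have a Fitting decomposition $\fa=\fa_0\oplus\fa_1$ into ideals of $\fg$. Here $\fg$ acts nilpotently on $\fa_0$, while $\fa_1=[\fg,\fa_1]$ contains no non-zero central element. Put
\[
A_0=A\cap G_{\fa_0},\qquad Z=A_0\cap Z(G),\qquad D_0=\tau(\OO A_0),\qquad D_Z=\tau(\OO Z).
\]
Since $A_0/Z$ is torsionfree, we can write $A_0=Z\times Y$. By Lemma \ref{finite}, $R_H$ and $D$ are finite over $D_0$.

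\medskip\noindent\emph{Step 2: $D_0$ is the completed group algebra $D_Z[[Y]]$, and $[\fg,\fa_0]\subseteq Z(\fg)$.} The ideal $I_0=I\cap\OO A_0$ is a faithful, $G$-invariant prime. Suppose that $\gamma\in G$ acts trivially on $A_0/A_0^{p^2}$ but non-trivially on $A_0$. Form $A_0\rtimes\Zp$, with the generator acting as $\gamma$. This group is uniform and nilpotent, and its centre is the group $A_0^\gamma$ of fixed points. The minimal ideals of its Lie algebra are central, so by Lemma \ref{basic}(iii) there is a faithful prime lying over $I_0$. By Corollary \ref{nilpotent} and Lemma \ref{basic}(i), $A_0^\gamma$ controls $I_0$.

So $I_0^\chi$ is centralised by an open subgroup of $G$, and hence lies in $Z$. This says that $D_0=D_Z[[Y]]$.

If $a\in A_0\cap N$, then some power of $\tau(a)-1$ lies in $\pi D_0$, by (\ref{padicAR}). Mapping $D_0$ onto the domain $kY$, we see that $a\in Z$. By Theorem \ref{modp}, it follows that $[\fg,\fa_0]\subseteq\fa_0\cap\fn\subseteq Z(\fg)$.

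\medskip\noindent\emph{Step 3: $\fa_1\neq0$.} Otherwise, each $x\in\fc(\fs)$ satisfies $[x,\fh]\subseteq\fa\cap Z(\fg)$, so $[x,\fh]=0$ by Corollary \ref{class2}. Since $\fg=\fs\oplus\fc(\fs)$ and $[\fs,\fa]=0$, this contradicts $[\fg,\fa]\neq0$.

\medskip\noindent\emph{Step 4: an eigenvector.} Choose a minimal ideal $\fm\subseteq\fa_1$ of $\fg$. Then $\fm=[\fg,\fm]\subseteq\fn$. By (\ref{bounded}) and (\ref{padicAR}), $\ell$ embeds $\fm$ equivariantly in $D[1/p]$. By Step 1 and Schur's lemma, $\ad\fg$ generates a field $\mathbb{F}\subseteq\End_{\Qp}\fm$, and $\Ad(\gamma)|_\fm\in\mathbb{F}$ for all $\gamma\in G$.

Let $K'/K$ be a finite extension which splits $\mathbb{F}$, with valuation ring $\OO'$. Let $D'$ be the quotient of $\OO'\otimes_{\OO}D$ by a minimal prime. It is a domain, finite over $D$, and it contains $D$ by flatness. An open subgroup $\Gamma$ of $G$ stabilises this minimal prime, and so acts $\OO'$-linearly on $D'$.

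The map $K'\otimes_{\Qp}\fm\to D'[1/p]$ induced by $\ell$ is non-zero, and its source has a basis of eigenvectors for $\mathbb{F}$. So there are a non-zero $f\in D'$ and an embedding $\iota:\mathbb{F}\to K'$ such that
\[
{}^\gamma f=\eta(\gamma)f\quad(\gamma\in\Gamma),\qquad\text{where }\eta(\gamma):=\iota(\Ad(\gamma)|_\fm).
\]

\medskip\noindent\emph{Step 5: its support.} Let $D_Z'$ and $D_0'$ be the $\OO'$-subalgebras of $D'$ generated by $D_Z$ and $D_0$. The surjection $D_Z'[[Y]]\to D_0'$ is injective on $D_0$, and its source is a domain integral over $D_0$, so it is an isomorphism. Let $r=[\Frac D':\Frac D_0']$, and let $f_0\in\Frac D_0'$ be the norm of $f$. It is non-zero and integral over $D_0'$, and ${}^\gamma f_0=\eta(\gamma)^rf_0$.

The Noetherian local domain $D_Z'$ is not a field, so it has a local embedding into a complete discrete valuation ring $\mathcal{V}$. The power series ring $\mathcal{V}[[Y]]$ is integrally closed, so it contains $f_0$. That is, $f_0$ is a $\mathcal{V}$-valued measure on $Y$.

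By Step 2, ${}^\gamma y=(\gamma,y)y$ with $(\gamma,y)\in Z$ for all $y\in Y$. So the action of $\gamma$ on $D_0'$ extends to the automorphism of $\mathcal{V}[[Y]]$ which multiplies a measure by the continuous character $y\mapsto\tau((\gamma,y))$. Thus the continuous function
\[
y\mapsto\tau((\gamma,y))-\eta(\gamma)^r
\]
annihilates $f_0$. Near any point where it is non-zero it has a bounded, continuous reciprocal, so it vanishes on the support of $f_0$.

Fix $y$ in this support, and put $b=\log y\in\fa_0$. Then $\tau((\gamma,y))=\eta(\gamma)^r$ for all $\gamma\in\Gamma$. As $I$ is faithful, $\gamma$ commutes with $y$ if and only if $\eta(\gamma)^r=1$. Taking $\gamma=\exp x$ with $x$ small, we get $\fc(b)=\fc(\fm)$. This is a proper subalgebra since $\fm\subseteq\fa_1$, and $[\fg,[\fg,b]]=0$ by Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take the tight triple of Proposition \ref{reduction}, and write $\fh=\fa\oplus\fs$ as above. Then $G_{\fa\oplus\fs}$ controls $P$. By Lemma \ref{semisimple}, each right ideal $({}^{g_i}I)KG$ meets $KG_\fs$ in a subspace of finite codimension, so the same is true of $P$ by (\ref{core}). The last assertion is Theorem \ref{resonance}.
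\end{proof}

\section{Non-standard Prime Ideals}

\subsection{A construction}

We detect non-standard primes using the following observation.

\begin{lemma}\label{detect}
Let $P$ be a faithful prime of $KG$. Suppose there is a closed subgroup $E$ with $E\cap Z(G)=1$, such that $P\cap\OO E'\neq0$ for every open subgroup $E'$ of $E$. Then $Z(G)$ does not control $P$. Moreover, for any continuous surjection $\widetilde G\to G$ of $p$-valuable groups, the preimage $\widetilde P$ of $P$ is not virtually standard.
\end{lemma}

\begin{proof}
For no open subgroup $U$ is $P\cap\OO U$ controlled by $Z(U)=U\cap Z(G)$. Otherwise $P\cap\OO(E\cap U)$ would be generated by $P\cap\OO=0$, by Lemma \ref{basic}(i). This gives the first claim.

Suppose that $\widetilde P\cap\OO\widetilde U$ is a finite intersection of standard primes $P_i$, where $\widetilde U$ is open and normal in $\widetilde G$, with image $U$ in $G$. We may assume that the $P_i$ are the minimal primes above this ideal, so they are conjugate. By Lemma \ref{conjugates}, each $P_i^\dagger$ has the same Lie algebra as $\widetilde P^\dagger=\ker(\widetilde G\to G)$, so it has trivial image in $G$. Since $P_i$ is standard, its image in $\OO U$ is therefore centrally generated. The centre of $\OO U$ is $\OO Z(U)$ by \cite[Corollary A]{centre}. So $Z(U)$ controls each of these images, and hence controls their intersection $P\cap\OO U$, a contradiction.
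\end{proof}

\begin{example}\label{example}
Put $q=1+p^2$. Let $A\cong\Zp^3$ have basis $z,t,u$, written multiplicatively, and let $G=A\rtimes\Zp$, where the generator $\gamma$ acts by
\[
{}^\gamma z=z,\qquad{}^\gamma t=tz^{p^2},\qquad{}^\gamma u=u^{q^{p^2}}.
\]
This is a metabelian uniform group of dimension four. Consider the homomorphism
\[
\OO A\to\OO[[t-1]],\qquad z\mapsto q,\quad t\mapsto t,\quad u\mapsto\exp(p^2t).
\]
It intertwines $\gamma$ with the automorphism $t\mapsto q^{p^2}t$. So its kernel is $G$-invariant, and
\[
J=(z-q)KG+(u-\exp(p^2t))KG
\]
is a proper two-sided ideal of $KG$.

Let $P$ be any prime of $KG$ containing $J$, for instance a maximal ideal. The minimal ideals of $\fg$ are $\Qp\log z$ and $\Qp\log u$, and the elements $z^{p^n}-1$ and $u^{p^n}-1$ are units modulo $J$. So $P$ is faithful. The subgroup $E$ generated by $t$ and $u$ meets $Z(G)$ trivially. For $E'$ open in $E$, the ring $\OO E'$ has Krull dimension three and its image in $\OO[[t-1]]$ has dimension two, so $P\cap\OO E'\neq0$. By Lemma \ref{detect}, $P$ is not virtually standard.
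\end{example}

The same construction works for any resonant pair.

\begin{proposition}\label{existence}
If $\fg$ has a simple ideal or a resonant pair, then $KG$ has a faithful prime satisfying the hypothesis of Lemma \ref{detect}.
\end{proposition}

\begin{proof}
Suppose first that $\fs$ is a simple ideal. Put $E=G_\fs$ and $C=G_{\fc(\fs)}$, so that $E\times C$ is open and normal in $G$. Let $V$ be a simple ideal of the $K$-Lie algebra $K\otimes_{\Qp}\fs$. It is $G$-stable, and $E$ acts on it faithfully and irreducibly. The image $\Lambda$ of $KE$ in $\End_KV$ is thus a simple algebra, with centre $K'$ say. The kernel of the surjection
\[
K(E\times C)\to\Lambda\otimes_KKC=\Lambda\otimes_{K'}K'C
\]
is faithful and $G$-invariant. It is prime, because $\Lambda$ is central simple over $K'$ and $K'C$ is a domain. By Lemma \ref{basic}(iii), a faithful prime $P$ of $KG$ lies over it. As $\Lambda$ is finite-dimensional, $P$ and $E$ are as required.

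Now suppose that $\fg$ has no simple ideal, so that its minimal ideals are abelian, and let $(b,\fm)$ be a resonant pair. The sum of all minimal ideals can be written as $Z(\fg)\oplus\fm\oplus\fm'$, where $\fm'$ is a sum of non-central minimal ideals. It does not contain $b$, since $0\neq[\fg,b]\subseteq Z(\fg)$. By the Jacobi identity, $b$ centralises $[\fg,\fg]\supseteq\fm\oplus\fm'$. Hence
\[
\fa:=\Qp b\oplus Z(\fg)\oplus\fm\oplus\fm'
\]
is an abelian ideal of $\fg$.

Since $\fc(\fm)=\fc(b)\supseteq[\fg,\fg]$, the space $\fm$ is one-dimensional over the field generated by the action of $\fg$. Embedding this field in a finite extension $K'$ of $K$, we obtain $\Qp$-linear maps $\alpha:\fg\to K'$ and $\xi:\fm\to K'$ with
\[
\xi([x,u])=\alpha(x)\xi(u),\qquad\ker\xi=0,\qquad\ker\alpha=\fc(\fm)=\fc(b).
\]
So $[x,b]\mapsto\alpha(x)$ is a well-defined injection $[\fg,b]\to K'$. After enlarging $K'$, extend it to an injective $\Qp$-linear map $\lambda:Z(\fg)\to K'$.

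Let $\OO'$ be the valuation ring of $K'$, and let $\Lambda$ be the completed group algebra of $G_{\fm'}$ over $\OO'[[t-1]]$. This is a commutative domain. For $n$ large, put $A=G_\fa^{p^n}$ and define a continuous homomorphism $\Phi:A\to\Lambda^\times$ by
\[
\Phi\big(\exp(jb+z+u+u')\big)=t^j\cdot\exp\big(\lambda(z)+\xi(u)t\big)\cdot\exp(u'),
\]
where $z\in Z(\fg)$, $u\in\fm$ and $u'\in\fm'$. Here $n$ is chosen so that $j\in\Zp$, that $\lambda(z),\xi(u)\in p^2\OO'$, and that $\exp(u')$ is an element of $G_{\fm'}$.

The map $\Phi$ is injective. Indeed, if the right hand side is $1$, then reducing modulo the maximal ideal of $\OO'$ gives $j=0$ and $u'=0$. Then $\lambda(z)+\xi(u)t=0$, so $z=u=0$.

Let $\gamma\in G$, with $x=\log\gamma$, act on $\Lambda$ by $t\mapsto\exp(\alpha(x))t$ and by conjugation on $G_{\fm'}$. We have
\[
\Ad(\gamma)b=b+[x,b],\qquad\lambda([x,b])=\alpha(x),\qquad\xi(\Ad(\gamma)u)=\exp(\alpha(x))\xi(u),
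\]
so $\Phi$ is equivariant. The kernel of $\Phi:\OO A\to\Lambda$ is therefore a faithful, $G$-invariant prime not containing $p$. By Lemma \ref{basic}(iii), a faithful prime $P$ of $KG$ lies over it.

Finally, let $E=\{a\in A:\log a\in\Qp b\oplus\fm\}$, which meets $Z(G)$ trivially. For $E'$ open in $E$, the ring $\Phi(\OO E')$ lies between $\OO[[t^{p^i}-1]]$ and $\OO'[[t-1]]$ for some $i$, so it has Krull dimension two. But $\OO E'$ has dimension $2+\dim\fm$. Hence $P\cap\OO E'\neq0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{A}]
(i) If $\fg$ has no simple ideal and no resonant pair, then in Theorem \ref{C} we have $\fs=0$ and $\fa\subseteq Z(\fg)$. So $Z(G)$ controls every faithful prime. The converse follows from Proposition \ref{existence} and Lemma \ref{detect}.

(ii) Suppose that $\fg$ is solvable and that no quotient of it has a resonant pair. Let $P$ be a prime of $KG$, and put $\fk=\Lie P^\dagger$. Since $P^\dagger$ is open in $G_\fk$, there is an open normal subgroup $U$ of $G$ with $U\cap G_\fk\subseteq P^\dagger$. By Lemma \ref{basic}(ii), $P\cap\OO U$ is the intersection of finitely many conjugate primes $P_i$. By Lemma \ref{conjugates}, $\Lie P_i^\dagger=\fk$, so $P_i^\dagger=U\cap G_\fk$. The group $U/P_i^\dagger$ is $p$-valuable with Lie algebra $\fg/\fk$, and the image of $P_i$ in its Iwasawa algebra is a faithful prime. This image is centrally generated by (i). So each $P_i$ is standard, and $P$ is virtually standard.

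Conversely, if the condition fails, then some quotient $\fg/\fk$ is simple or has a resonant pair. Proposition \ref{existence} and Lemma \ref{detect}, applied to the surjection $G\to G/G_\fk$, give a prime of $KG$ which is not virtually standard.

It remains to show that $\fg$ has no resonant pair when $\ad\fg$ is closed under Jordan decomposition. This suffices, because the property passes to quotients, and holds for nilpotent and for algebraic Lie algebras. Suppose $(b,\fm)$ is resonant. Given $x\in\fg$, write $x=x_s+x_n$, where $\ad x_s$ and $\ad x_n$ are the semisimple and nilpotent parts of $\ad x$. Since $(\ad x_s)^2b=0$, we have $x_s\in\fc(b)$. Since $\fc(\fm)=\fc(b)\supseteq[\fg,\fg]$, the algebra $\fg$ acts on $\fm$ through a field, so $x_n\in\fc(\fm)$. Hence $\fc(b)=\fg$, a contradiction.
\end{proof}

\end{document}
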